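\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfw}{\mathsf w}
\newcommand{\sfS}{\mathsf S}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
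\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pfstep}[1]{\par\smallskip$\bullet$ \textit{#1}}

\begin{document}

\title[The ground state energy determines the well]{The Ground State Energy of a Particle-in-Well System Determines the Shape of a Generic Convex Well}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum particle in a planar well of finite depth always has a ground state. We prove that for a generic smooth strictly convex well, the energy of this state, known on an arbitrarily short interval of depths, determines the well up to congruence among all bounded measurable sets. No symmetry, analyticity, or closeness to a disk is assumed.

The proof has three parts. First, for a generic well, all excited energies are analytic continuations of the ground state energy. Second, these energies detect convexity and smoothness. Third, their continuation to whispering gallery resonances yields a hierarchy of invariants from which we recover the curvature of the boundary.
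\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup and main results}

By a \emph{well} we mean a bounded measurable set $\Omega\subset\R^2$ of positive measure. Wells that differ by a null set are identified. The particle-in-well operator of depth $h^{-2}$ is
\[
 P_h=-\Delta+h^{-2}\one_{\Omega^\complement},\qquad h>0,
\]
with domain $H^2(\R^2)$. Its spectrum below $h^{-2}$ consists of finitely many eigenvalues $\lambda_1^h(\Omega)<\lambda_2^h(\Omega)\le\cdots$, and there is at least one for every $h$ \cite{Si}. For smooth domains, Hintz and Moser \cite{HM} proved that $h\mapsto\lambda_1^h(\Omega)$ is smooth down to $h=0$, where it equals the first Dirichlet eigenvalue, and they computed its derivative there. Here we go in the opposite direction and recover the well from this function.

Let $\cD$ be the space of bounded, simply connected, smooth domains in $\R^2$ with the $C^\infty$ topology. Let $\cC\subset\cD$ be the open subset of domains whose boundary has positive curvature. Both are Baire spaces, so their residual subsets are dense.

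\begin{thm}[The ground state energy determines the well]\label{ThmMain}
For all $\Omega$ in a residual subset of $\cC$, the following holds. If $\tilde\Omega$ is any well such that
\[
 \lambda_1^h(\tilde\Omega)=\lambda_1^h(\Omega)\quad\text{for all $h$ in some nonempty open interval,}
\]
then $\tilde\Omega$ is the image of $\Omega$ under an isometry of $\R^2$.
\end{thm}

The problem is formally determined: both the datum and the unknown are functions of one variable. We deduce Theorem~\ref{ThmMain} from three results. Call two wells \emph{isospectral} if for every $h>0$ they have the same eigenvalues below $h^{-2}$, with multiplicity.

\begin{thm}[One eigenvalue determines all others]\label{ThmIrr}
For all $\Omega$ in a residual subset of $\cD$, the following holds. If $\Omega$ and a well $\tilde\Omega$ have a common eigenvalue below $h^{-2}$ for every $h$ in some nonempty open interval, then they are isospectral.
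\end{thm}

In particular, any excited state can replace the ground state in Theorem~\ref{ThmMain}. The next result needs no genericity.

\begin{thm}[Convexity and smoothness]\label{ThmReg}
A well that is isospectral to some $\Omega\in\cC$ belongs to $\cC$ and has the same perimeter as $\Omega$.
\end{thm}

\begin{thm}[Recovery of the curvature]\label{ThmCurv}
Let $\Omega\in\cC$ have perimeter $L$ and curvature $\kappa(s)$, where $s\in\T=\R/L\Z$ is arclength. Suppose that
\begin{enumerate}
\item[(K1)] $\kappa$ is a Morse function;
\item[(K2)] $\kappa$ is not real analytic on any interval;
\item[(K3)] the map $(s,\pm)\mapsto\bigl((\pm1)^m\kappa^{(m)}(s)\bigr)_{m\ge0}$ is injective on $\T\times\{+,-\}$.
\end{enumerate}
Then every well isospectral to $\Omega$ is congruent to $\Omega$.
\end{thm}

The eigenvalues for all depths lie on one complex curve, the zero set of a Birman--Schwinger determinant. The planar resolvent has a logarithmic branch point, and on distant sheets of the logarithm this curve degenerates to the spectral curve of a rank two perturbation. We use this to prove Theorem~\ref{ThmIrr}. The monodromy around the branch point also produces the two invariants behind Theorem~\ref{ThmReg}.

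For Theorem~\ref{ThmCurv} we follow the curve to high energies above the top of the well. Its almost real points there are whispering gallery resonances. A ray meeting the wall at a small angle acquires a phase that depends on the angle and on the depth. Varying the depth therefore reveals the distribution of reflection angles along each formal invariant curve of the billiard map. If two different curvature functions produce the same distributions, then the pieces on which they differ solve an analytic system of ordinary differential equations, which (K2) forbids.

\begin{rmk}[Scope]
We do not know whether genericity is necessary in Theorem~\ref{ThmMain}, or whether the Taylor series of $\lambda_1^h$ at $h=0$ already determines the well. Our arguments are specific to the plane. They use the variation of the depth throughout, and so do not apply to the Dirichlet spectrum alone.
\end{rmk}

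\subsection{Related literature}

Kac's question \cite{Ka} for the Dirichlet spectrum has a negative answer in general \cite{GWW}. For the Steklov spectrum there are even strictly convex counterexamples \cite{HST}. Positive results in the Dirichlet case include those of Zelditch \cite{Ze}, within a generic class of analytic domains with a symmetry, and of Hezari--Zelditch \cite{HZ}, for ellipses of small eccentricity. De Simoi--Kaloshin--Wei \cite{DKW} proved rigidity under symmetric deformations near the disk. The recovery of a symmetric one-dimensional potential from its ground state energy, as a function of the coupling constant, was studied by Hall \cite{Ha}. We know of no earlier result of this kind for wells of general shape.

Theorem~\ref{ThmIrr} is an analogue of a phenomenon found by Bender--Wu \cite{BW} for the anharmonic oscillator; see Eremenko--Gabrielov \cite{EG} for proofs in one dimension. The monodromy of the even-dimensional resolvent was used to count resonances by Christiansen--Hislop \cite{CH}.

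Our quasimodes use the Airy function ansatz of Babich--Buldyrev \cite{BB}, matched to an exterior layer of width $h$ as in \cite{HM}. Whispering gallery resonances of transparent obstacles were constructed by Popov--Vodev \cite{PV}; see also \cite{BDM}. The principle that quasimodes produce resonances is due to Stefanov--Vodev and Tang--Zworski; see \cite{TZ}. Spectral invariants attached to nearly glancing rays go back to Marvizi--Melrose \cite{MM}. Popov--Topalov \cite{PT} used quasimodes to show that averages over invariant tori are preserved by isospectral deformations. The idea of passing from integral invariants to sums over the branches of an inverse function is taken from Colin de Verdi\`ere \cite{CdV}.

\subsection{Outline}
Theorem~\ref{ThmIrr} is proved in \S\ref{SCurve} and Theorem~\ref{ThmReg} in \S\ref{SReg}. We construct quasimodes in \S\ref{SQM} and show in \S\ref{SRes} that their phases yield spectral invariants. Theorems~\ref{ThmCurv} and~\ref{ThmMain} follow in \S\ref{SRec}.

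\subsection{Notation}
\begin{itemize}
\item Objects attached to $\tilde\Omega$ carry a tilde, and $\oint$ denotes integration over $\T$.
\item The constants in $\lesssim$ and $\sim$ may depend on the wells, but not on the asymptotic parameters.
\item $J_n$, $I_0$, $K_0$, and $H_n=H_n^{(1)}$ are the usual Bessel functions. The zeros of the Airy function are $-a_1>-a_2>\cdots$.
\end{itemize}

\section{The spectral curve}\label{SCurve}

\subsection{The Birman--Schwinger determinant}

For $w\in\C$, let $A(w)$ be the operator on $L^2(\Omega)$ with kernel $\frac1{2\pi}K_0(e^w|x-x'|)$. The series expansion of $K_0$ gives
\begin{equation}\label{EqMono}
 A(w)=A_0(e^{2w})-\frac{w}{2\pi}B(e^{2w}),\qquad A(w+i\pi m)=A(w)-\frac{im}2B(e^{2w})
\end{equation}
for $m\in\Z$. Here $A_0$ and $B$ are entire families of Hilbert--Schmidt operators. The kernel of $B(q)$ is $I_0(\sqrt q\,|x-x'|)$, and that of $A_0(0)$ is $-\frac1{2\pi}\log|x-x'|$ plus a constant. We set
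\[
 D(\alpha,w)={\det}_2(1-\alpha A(w)),\qquad \Sigma=\{D=0\}\subset\C^2 .
\]

For real $w$ we have $A(w)=\one_\Omega(-\Delta+e^{2w})^{-1}\one_\Omega$. By the Birman--Schwinger principle, $h^{-2}-e^{2w}$ is an eigenvalue of $P_h$ if and only if $h^2$ is an eigenvalue of $A(w)$, and the multiplicities agree. Hence two wells are isospectral if and only if $D=\tilde D$.

Since $0<-A'(w)\le2A(w)$, no eigenvalue reaches $0$ at a finite real $w$. Analytic perturbation theory thus labels the eigenvalues as real analytic decreasing functions $\mu_j\colon\R\to(0,\infty)$, which we call \emph{branches}. Computing the trace of $-A'(w)$ in an eigenbasis gives
\begin{equation}\label{EqSum}
 \sum_j\bigl(-\mu_j'(w)\bigr)=\frac{|\Omega|}{2\pi},\qquad -\mu_j'(w)>0 .
\end{equation}
The operator $B(0)$ has rank one and trace $|\Omega|$. As $w\to-\infty$, one branch therefore satisfies $\mu_1(w)=|\Omega||w|/2\pi+\cO(1)$, and all others are bounded. Each curve $w\mapsto(1/\mu_j(w),w)$ lies in an irreducible component of $\Sigma$.

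\subsection{Three generic conditions}

Let $\nu(q)$ be the holomorphic germ of the eigenvalue of $B(q)$ with $\nu(0)=|\Omega|$. Let $\Pi$ be the orthogonal projection of $L^2(\Omega)$ onto functions of mean zero, and let $T=\Pi A_0(0)\Pi$, a positive operator on the range of $\Pi$. Define
\begin{gather*}
 d(\alpha)={\det}_2(1-\alpha T),\qquad M_{ij}(\alpha)=\frac1{4\pi}\langle(1-\alpha T)^{-1}\Pi x_i,x_j\rangle\quad(i,j=1,2),\\
 Q=d^2\bigl((\tr M)^2-4\det M\bigr).
\end{gather*}
The function $Q$ is entire.

\begin{prop}[Genericity]\label{PropGen}
The following hold on a residual subset of $\cD$.
\begin{enumerate}
\item[(G1)] $\nu$ does not extend to an entire function.
\item[(G2)] $Q$ is not the square of an entire function.
\item[(G3)] The nonzero eigenvalues of $T$ are simple, and their eigenfunctions satisfy $\int_\Omega x_1u\ne0$.
\end{enumerate}
\end{prop}

We need a classical fact going back to Hartogs.

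\begin{lemma}[Propagation of entirety]\label{LemHartogs}
Let $U\subset\C$ be open and connected, and let $F(v,x)=\sum F_n(v)x^n$ be holomorphic near $U\times\{0\}$. If $F(v,\cdot)$ is entire for all $v$ in a nondegenerate real interval in $U$, then it is entire for all $v\in U$.
\end{lemma}
\begin{proof}
The functions $n^{-1}\log|F_n|$ are subharmonic and locally uniformly bounded above. They tend to $-\infty$ on the interval, which has positive harmonic measure. By Fatou's lemma they tend to $-\infty$ everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropGen}]
\pfstep{Openness of {\rm(G1)} and {\rm(G2)}.} If $\nu$ is entire, then $\nu(q)$ lies in the spectrum of $B(q)$ for all $q$, so
\begin{equation}\label{EqNuBd}
 |\nu(q)|\le|\Omega|\exp\bigl(|q|^{1/2}\operatorname{diam}\Omega\bigr).
\end{equation}
By Montel's theorem, the failure of (G1) is a closed condition. So is the failure of (G2), since $Q$ depends continuously on $\Omega$, even under $L^1$ convergence of $\one_\Omega$ within a fixed ball.

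\pfstep{Examples.} Take two small disks at distance $1$, joined by a much thinner channel. Let them shrink so that the normalized area measure tends to two point masses $m_1\ne m_2$. The germ $\nu/|\Omega|$ tends to
\[
 \tfrac12+\tfrac12\sqrt{(m_1-m_2)^2+4m_1m_2I_0(\sqrt q)^2}.
\]
The function $I_0(\sqrt q)$ has order $\frac12$, so it takes every complex value, and its critical values are real. Thus the radicand has a simple zero and the limit is not entire. By \eqref{EqNuBd}, some domain in this family satisfies (G1).

Next take three disks with fixed centers and radii $r\sqrt{m_i}$, where the $m_i$ are distinct. As $r\to0$, the operator $T/(\frac12r^2|\log r|)$ converges, after rescaling the disks, to the compression of $\operatorname{diag}(m_1,m_2,m_3)$ to the orthogonal complement of $(\sqrt{m_i})_i$. This matrix has distinct eigenvalues $t_1,t_2>0$. After the corresponding rescaling of $\alpha$, a multiple of $M$ converges, for $\alpha$ nonreal or zero, to
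\[
 \frac{v_1v_1^T}{1-\alpha t_1}+\frac{v_2v_2^T}{1-\alpha t_2}.
\]
Any basis $v_1,v_2$ of $\R^2$ can be obtained by placing the centers suitably. For $v_1=(1,0)$ and $v_2=(1,1)/\sqrt2$, the discriminant is $(1-\alpha t_1)^{-2}+(1-\alpha t_2)^{-2}$. It has simple nonreal zeros and does not vanish at $0$. Fixing a small $r$ and adding thin channels, we obtain a domain in $\cD$ for which $Q$ has a simple zero and $Q(0)\ne0$.

\pfstep{Density of {\rm(G1)} and {\rm(G2)}.} Join a given domain to the relevant example by an isotopy $\Phi_v$, $0\le v\le1$, of embeddings of the closed disk. By approximation, we may take $\Phi_v$ polynomial in $v$. For $v$ in a complex neighborhood of $[0,1]$,
\[
 \Re\sum_j\bigl(\Phi^j_v(x)-\Phi^j_v(x')\bigr)^2\gtrsim|x-x'|^2 .
\]
After pulling back the operators to the disk, we see that $\nu$ and $Q$ depend holomorphically on $v$. Suppose that (G1), respectively (G2), fails for all small $v\ge0$. Apply Lemma~\ref{LemHartogs} to $\nu$, respectively to $(Q(\alpha)/Q(0))^{1/2}$ away from the isolated $v$ with $Q(0)=0$. The condition then fails at $v=1$, a contradiction.

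\pfstep{Condition {\rm(G3)}.} Identify $\mathcal H=\{u\in H^1_{\rm loc}(\R^2):\nabla u\in L^2\}$ with $H^1(\mathbb S^2)$ by stereographic projection. The eigenfunctions of $T$ with eigenvalue $1/\alpha$ are the restrictions of the solutions $u\in\mathcal H$ of
\begin{equation}\label{EqThr}
 -\Delta u=\alpha\one_\Omega u .
\end{equation}
A nonzero solution cannot vanish on all of $\pa\Omega$: it would vanish outside $\Omega$, and hence everywhere by unique continuation.

Move the boundary with normal velocity $V$, and denote derivatives along the deformation by dots. The form $\int_\Omega uu'$ on $\mathcal H$ has derivative $\int_{\pa\Omega}Vuu'$. If a multiple eigenvalue did not split to first order for any $V$, two orthonormal eigenfunctions would satisfy $u_1u_2=u_1^2-u_2^2=0$ on $\pa\Omega$, which is impossible. So simplicity of the first $n$ eigenvalues is an open and dense condition.

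It remains to exclude that a simple eigenvalue has $\int_\Omega x_1u=0$ on an open set of domains. In that case the Fredholm alternative gives a unique solution $g\in x_1+\mathcal H$ of \eqref{EqThr} with $\int_\Omega gu=0$. Let $(\alpha_t,u_t)$ belong to the deformed domain $\Omega_t$. Test the equation of $u_t$ with $g-x_1$, and that of $g-x_1$ with $u_t$. Since $\int_{\Omega_t}x_1u_t=0$, we get
\[
 \alpha_t\int_{\Omega_t}gu_t=\alpha\int_\Omega gu_t .
\]
Differentiation gives $\int_{\pa\Omega}Vgu=0$. Thus $gu=0$ on the boundary of every domain in our open set.

Choose a closed arc on which $u$ has no zeros, and $V\not\equiv0$ supported in its interior with $\int_{\pa\Omega}Vu^2=0$. Then $\dot\alpha=0$ and $Vg=0$, so $\dot g\in\mathcal H$ solves \eqref{EqThr}, and $\dot g=cu$. The family $g_t$ is differentiable in $H^1_{\rm loc}$, continuous in $C^1_{\rm loc}$, and vanishes on the deformed arc. Hence $cu+V\pa_ng=0$ on the arc. Outside the support of $V$ this gives $c=0$. So $g$ has zero Cauchy data on a subarc and vanishes outside $\Omega$, contradicting $g\in x_1+\mathcal H$.
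\end{proof}

\subsection{Proof of Theorem~\ref{ThmIrr}}
Assume (G1)--(G3). We show first that all branches lie in one irreducible component of $\Sigma$.

\pfstep{Step 1. The limit curve.} Put $p=1/w$ and $z=we^{2w}$, so that $e^{2w}=pz$. By \eqref{EqMono}, $A(w)$ is the sum of $-B(0)/2\pi p$ and an entire function of $(p,z)$. Let $(\alpha,z)$ range over a compact subset of $(\C\setminus0)\times\C$ and let $p$ be small. The Schur complement of $1-\alpha A(w)$ with respect to the constants is then holomorphic in $(\alpha,p,z)$ and equals
\[
 1-\alpha(T+zT_1)+\cO(p),\qquad T_1=\frac1{4\pi}\sum_i\langle\cdot,\Pi x_i\rangle\Pi x_i .
\]
Call its regularized determinant $F(\alpha,p,z)$. Up to a nonvanishing factor,
\[
 F(\alpha,0,z)=d(\alpha)\bigl(1-\alpha z\tr M(\alpha)+\alpha^2z^2\det M(\alpha)\bigr).
\]
This is a polynomial in $z$ with entire coefficients, of degree two because $\det M(0)>0$. By (G3), the zeros $\alpha_n$ of $d$ are simple and $d\tr M\ne0$ there, so the coefficients have no common zero. By (G2), the discriminant $\alpha^2Q$ has a zero of odd order. Hence the zero set $\Sigma_0$ of this polynomial is irreducible.

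\pfstep{Step 2. The bounded branches.} Near $(\alpha_n,0,0)$, the set $F=0$ is a graph $\alpha=\alpha_n(p,z)$, along which the kernel is one-dimensional. Each bounded branch has a positive limit as $w\to-\infty$. It is therefore given by one of these graphs for very negative $w$, and different branches belong to different $n$. In particular, no branch is repeated.

Fix two indices $n,n'$. The set
\[
 U_r=\{w:\Re w<-1,\ |we^{2w}|<r\}
\]
is connected, since it meets every horizontal line in a ray pointing to the left. On $U_r$, both $p$ and $z$ tend to $0$ uniformly as $r\to0$. For small $r$, each of the two graphs thus defines a connected smooth piece of $\Sigma$ over $U_r$.

Choose $0<|z_*|<r$. By Step~1, the points $(\alpha_n(0,z_*),z_*)$ and $(\alpha_{n'}(0,z_*),z_*)$ can be joined by a path in $\Sigma_0$ on which $\alpha z\,\pa_\alpha F\ne0$. For large $m$, its $z$-component lifts through $z=we^{2w}$ to a path with $\Im w=\pi m+\cO(1)$. The endpoints of the lift lie in $U_r$, and $p\to0$ uniformly along it as $m\to\infty$. By the implicit function theorem, analytic continuation along the lift carries the first graph to the second. So all bounded branches lie in one component.

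\pfstep{Step 3. The unbounded branch.} Suppose that the component $\Sigma_1$ containing $\mu_1$ contains no other branch. For $j\ge3$ let $t_j(w)=\sum\alpha^{-j}$, summed with multiplicity over $(\alpha,w)\in\Sigma_1$. The terms with $|\alpha|>R$ contribute at most $R^{2-j}\|A(w)\|_{\rm HS}^2$, so $t_j$ is entire. For all but countably many real $w$ we have $t_j=\mu_1^j$. Hence $\mu_1=t_4/t_3$ is meromorphic with entire cube, and so is entire. By continuation it takes values in the spectrum of $A(w)$.

By \eqref{EqMono}, the entire functions $\frac{2i}m\mu_1(w+i\pi m)$, $m\ge1$, are locally uniformly bounded. When $\Re w$ is very negative, $-2\pi A(w)/w$ is close to $B(0)$, and $-2\pi\mu_1(w)/w$ is its unique eigenvalue near $|\Omega|$. In this half plane our functions therefore converge to $\nu(e^{2w})$. By Vitali's theorem, $\nu(e^{2w})$ extends to an entire function of $w$ with period $i\pi$. Thus $\nu$ is entire, contrary to (G1).

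\pfstep{Step 4. Conclusion.} The hypothesis on $\tilde\Omega$ implies that some branch of $\Omega$ meets some branch of $\tilde\Omega$ in uncountably many points, so the two coincide. By Steps 2 and 3, $\tilde D$ vanishes along every branch of $\Omega$. These are therefore all branches of $\tilde\Omega$. Comparing the unbounded ones gives $|\Omega|=|\tilde\Omega|$. By \eqref{EqSum}, $\tilde\Omega$ has no further branches, so $D=\tilde D$.\qed

\section{Convexity and smoothness}\label{SReg}

The \emph{distance distribution} of a well is the image of Lebesgue measure on $\Omega\times\Omega$ under $(x,x')\mapsto|x-x'|$. For $\omega>0$ we also define
\[
 \cN(\omega)=\int_\Omega\int_{\Omega^\complement}\int_\Omega K_0(\omega|x-y|)K_0(\omega|y-z|)I_0(\omega|x-z|)\,dx\,dy\,dz .
\]

\begin{lemma}[Two invariants]\label{LemInv}
Isospectral wells have the same distance distribution and the same function $\cN$.
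\end{lemma}
\begin{proof}
The function $D$ determines $\tr A^2$ and $\tr A^3$. By \eqref{EqMono} it determines $\tr B^2$ and $\tr A^2B$. The Taylor coefficients of $\tr B(q)^2$ are positive multiples of the even moments of the distance distribution, which is thus determined. If $y$ is integrated over $\Omega$ in the definition of $\cN$, the result is $4\pi^2\tr A^2B$ at $e^w=\omega$. If it is integrated over $\R^2$, the result is the integral of a function of $|x-z|$. The difference of the two is $\cN$.
\end{proof}

\begin{lemma}[Decay of $\cN$]\label{LemN}
Let $\omega\to\infty$.
\begin{enumerate}
\item If $\Omega\in\cC$, then $\cN\lesssim\omega^{-11/3}$.
\item If $\Omega$ is not convex up to a null set, then $\cN\gtrsim\omega^{-2}$.
\item If $\Omega$ is smooth and its curvature has a zero, then $\cN\gtrsim\omega^{-18/5}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $r_1=|x-y|$, $r_2=|z-y|$, $r_3=|x-z|$, and $\mathfrak e=r_1+r_2-r_3$. We have $K_0(r)\lesssim r^{-1/2}e^{-r}$ and $I_0(r)\lesssim(1+r)^{-1/2}e^r$, with matching lower bounds for $r\ge1$.

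\pfstep{Part (1).} By symmetry assume $r_1\le r_2$. Either $r_3\ge r_2/2$ or $\mathfrak e\ge r_2/2$. In both cases the integrand is
\[
 \lesssim\omega^{-3/2}r_1^{-1/2}r_2^{-1}e^{-\omega\mathfrak e/2}.
\]
Let $t=\dist(y,\Omega)$. Choose coordinates in which $y=(0,-t)$ and $\Omega\subset\{x_2\ge cx_1^2\}$. Let $\vartheta_1,\vartheta_2\in[0,\frac\pi2]$ be the angles that $x-y$ and $z-y$ make with the horizontal, and put $\vartheta=\vartheta_1+\vartheta_2$. The angle between these vectors is at most $\pi-\vartheta$, so the law of cosines gives $\mathfrak e\gtrsim r_1\vartheta^2$.

For $t\ge1$ we get $\mathfrak e\gtrsim t$, and the contribution is exponentially small. For $t\le1$, the inequality $r_j\sin\vartheta_j\ge t+cr_j^2\cos^2\vartheta_j$ gives $t\le r_1\vartheta$ and $r_2\lesssim\vartheta$. Using polar coordinates about $y$, and integrating first in $t$, $r_2$, and $\vartheta_1$, we obtain
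\begin{align*}
 \cN&\lesssim\omega^{-3/2}\int_0^\pi\vartheta^3\int_0^{C\vartheta}r_1^{3/2}e^{-c\omega r_1\vartheta^2}\,dr_1\,d\vartheta\\
 &\lesssim\omega^{-3/2}\int_0^\pi\vartheta^3\min\bigl(\vartheta,(\omega\vartheta^2)^{-1}\bigr)^{5/2}d\vartheta\lesssim\omega^{-11/3}.
\end{align*}

\pfstep{Part (2).} Suppose $\liminf\omega^2\cN=0$. Fix $\eta>0$ and restrict the integral to $r_3\ge\eta$ and $y=(1-\theta)x+\theta z+un$. Here $n$ is a unit normal to $z-x$, $\theta\in[\frac13,\frac23]$, and $|u|\le\omega^{-1/2}$. On this set the integrand is $\gtrsim\omega^{-3/2}$. By the continuity of translations in $L^1$, and since $\eta$ is arbitrary, there is a $\theta$ such that $(1-\theta)x+\theta z\in\Omega$ for almost all $(x,z)\in\Omega^2$.

The image of Lebesgue measure on $\Omega^2$ under this map has a continuous density. The open set where it is positive is contained in the set $\Omega^1$ of density points of $\Omega$, and it contains $(1-\theta)\Omega^1+\theta\Omega^1$. So $\Omega^1$ is open and stable under this convex combination, and hence convex.

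\pfstep{Part (3).} Near the zero, the boundary is a graph with $|x_2|\lesssim|x_1|^3$. Put $l=\omega^{-1/5}$. Let $x,y,z$ range over three rectangles of size $l\times l^3$, at height $\cO(l^3)$ and with horizontal separations $\sim l$. Choose the middle one outside $\Omega$ and the other two inside. Then $\mathfrak e\lesssim l^5=\omega^{-1}$, so $\cN\gtrsim(\omega l)^{-3/2}l^{12}=\omega^{-18/5}$.
\end{proof}

\begin{lemma}[Smoothness]\label{LemSmooth}
Let $\tilde\Omega$ be a convex well with the same distance distribution as some $\Omega\in\cC$. Then $\tilde\Omega$ is smooth and has the same perimeter $L$.
\end{lemma}
\begin{proof}
\pfstep{H\"older regularity.} For a convex set, let $X(\ell)$ be the length of the chord on the line $\ell$. Then
\[
 \iint|x-x'|^m\,dx\,dx'=\frac2{(m+2)(m+3)}\int X^{m+3}\,d\ell,\qquad m\ge0,
\]
and the measure of $\{X>0\}$ is the perimeter \cite[Chapters 3 and 4]{Sa}. So the two wells have the same distribution of chord lengths and the same perimeter. In particular, $\{0<\tilde X\le l\}$ has measure $\cO(l^2)$.

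Parametrize $\pa\tilde\Omega$ by arclength, with $\gamma'=e^{i\varphi}$ and $\varphi$ increasing. Take a short arc of length $3l$, and let $\beta$ be the increment of $\varphi$ on its middle third. By Crofton's formula, the measure of the lines meeting the arc twice is its length minus the length of its chord. This is $\gtrsim l\beta^2$. Hence $\beta^2\lesssim l$, so $\varphi\in C^{1/2}$.

\pfstep{A local functional.} Given $N$, choose a real even $f\in C_c^\infty(-1,1)$, $f\neq0$, such that $\hat f\ge0$ and $\hat f$ vanishes to order $N$ at $0$. By the divergence theorem, the distance distribution determines
\[
 \frac1r\oint\oint f\Bigl(\frac{|\gamma(s)-\gamma(s')|}r\Bigr)\gamma'(s)\cdot\gamma'(s')\,ds\,ds' .
\]
For small $r$, this equals $\Psi_r[\varphi]=\oint\cE[\varphi(s+r\,\cdot)]\,ds$, where
\[
 \cE[\phi]=\int_{-2}^2f\Bigl(\Bigl|\int_0^ue^{i\phi}\Bigr|\Bigr)\cos(\phi(u)-\phi(0))\,du .
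\]
We record three properties.
\begin{enumerate}
\item[(a)] If $\rho$ is small and $|\phi^{(j)}|\lesssim\rho^j$ for all $j\ge1$, then $\cE[\phi]=\cO(\rho^N)$. Indeed, the substitution $v=u|\int_0^1e^{i\phi(tu)}dt|$ gives $\cE=\int fG\,dv$ with $G^{(N)}=\cO(\rho^N)$.
\item[(b)] $\cE$ is unchanged by adding constants to $\phi$. Its Hessians at $\phi$ and at $0$, evaluated on $\psi$, differ by $\cO(\operatorname{osc}\phi)(\|\psi\|_{L^2}^2+|\psi(0)|^2)$.
\item[(c)] The quadratic part of $\cE$ at $0$ is
\[
 -\frac12\int\bigl[f(u)(\phi(u)-\phi(0))^2+uf'(u)\operatorname{Var}_{[0,u]}\phi\bigr]du .
\]
Evaluating on exponentials and integrating by parts shows that the quadratic part of $\Psi_r$ is the form of the Fourier multiplier $m(r\xi)$, where
\[
 m(\xi)=\hat f(\xi)-m_1(\xi)=(\xi m_1(\xi))',\qquad m_1(\xi)=\int_0^1t\hat f(t\xi)\,dt .
\]
\end{enumerate}
Applying (a) to the smooth well $\Omega$ gives $\Psi_r[\varphi]=\cO(r^N)$.

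\pfstep{Bootstrap.} Let $c_\xi$, $\xi\in\frac{2\pi}L\Z$, be the Fourier coefficients of $\varphi-2\pi s/L$ in an orthonormal basis. Suppose that $\sum_{|\xi|>1/r}|c_\xi|^2=\cO(r^p)$, as is true for $p=0$. Let $\rho=r^\eta$, where $0<\eta<\frac16$ and $2\eta p\le\frac1{12}$. Choose $N$ with $\eta N\ge p+\frac14$.

Write $\varphi=\varphi_0+\psi_1+\psi_2$, where $\psi_1$ contains the frequencies $\rho^2<r|\xi|\le\rho$ and $\psi_2$ those with $r|\xi|>\rho$. Since $\varphi\in C^{1/2}$, we have $\|\psi_j\|_\infty\lesssim r^{1/3}$. Bernstein's inequality and (a) give $\Psi_r[\varphi_0+\psi_1]=\cO(\rho^N)$. The $L^2$ gradient of $\Psi_r$ at $\varphi_0$ is built from smooth functions and averages of translates of $\varphi_0$, so its $j$-th derivative is $\cO((\rho^2/r)^j)$. Its pairing with $\psi_2$ is therefore $\cO(\rho^\infty)$.

Expand $\Psi_r[\varphi]$ and $\Psi_r[\varphi_0+\psi_1]$ about $\varphi_0$ and subtract. By (b), (c), and $m(\xi)=\cO(|\xi|^N)$,
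\[
 \Bigl|\sum_\xi m(r\xi)|c_\xi|^2\Bigr|\lesssim\rho^N+r^{1/3}\|\psi_1+\psi_2\|_{L^2}^2\lesssim r^{p+1/4}.
\]
Averaging over scales in $(0,r)$ replaces $m$ by $m_1$, which is positive away from $0$. Hence $\sum_{1\le r|\xi|\le2}|c_\xi|^2\lesssim r^{p+1/4}$, and we may replace $p$ by $p+\frac14$. By induction, $\varphi$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmReg}]
Let $\tilde\Omega$ be isospectral to $\Omega$. By Lemmas~\ref{LemInv} and~\ref{LemN}, we have $\tilde\cN\lesssim\omega^{-11/3}$, and $\tilde\Omega$ is convex. Lemma~\ref{LemSmooth} gives smoothness and the equality of perimeters. Since $\frac{18}5<\frac{11}3$, the curvature has no zero.
\end{proof}

\section{Construction of whispering gallery quasimodes}\label{SQM}

\subsection{Normal coordinates and scales}

Let $\Omega\in\cC$, and let $t$ be the signed distance to $\pa\Omega$, positive inside. For $t<t_0$, with $t_0>0$ small,
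\[
 \Delta=g^{-1}\pa_tg\pa_t+(g^{-1}\pa_s)^2,\qquad g=1-\kappa(s)t\ge\tfrac12 .
\]
We put $b=(2\kappa)^{1/3}$. We use two small parameters $\eps$ and $\tau$ with $\frac12\le\tau\eps^{-\delta}\le2$, where $\delta>0$ is a small irrational number. Set
\begin{gather*}
 \hbar=\eps^3,\qquad h=\eps^2\tau,\qquad\sigma=h/\hbar,\qquad k^2=\hbar^{-2}-h^{-2},\qquad y=t/\eps^2,\\
 \cL=\eps^4(P_h-\hbar^{-2})=\eps^4(-\Delta-k^2-h^{-2}\one_\Omega).
\end{gather*}
Exponents $C$ in expressions $\tau^{\pm C}$ will depend only on the wells. We fix $\delta$ so small that $C\delta<\frac1{10}$ for the finitely many that occur.

\subsection{The formal solution}

Let $-a$ be a zero of $\Ai$, and put $I=a\eps^2$. In this subsection $t,I,\sigma,\hbar$ are independent formal variables, of \emph{degrees} $2,2,-1,3$ respectively. In $\Omega$ we use the ansatz $u=e^{i\theta/\hbar}\Ai(\hbar^{-2/3}\zeta)$. It solves $\cL u=0$ provided that
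\begin{equation}\label{EqEik}
 \nabla\theta\cdot\nabla\theta-\zeta\,\nabla\zeta\cdot\nabla\zeta-1=i\hbar\Delta\theta,\qquad 2\nabla\theta\cdot\nabla\zeta=i\hbar\Delta\zeta .
\end{equation}
We describe $\theta$ by $\xi=\theta_s|_{t=0}$ and $\eta=\theta_t$.

\begin{lemma}[Interior solution]\label{LemInt}
Let $Z(s)$ be an indeterminate function, all of whose derivatives are assigned degree $2$, as is $Z$. Then \eqref{EqEik} has a formal solution
\[
 \zeta=\sum_{n\ge2}\zeta_n,\qquad \xi=1+\sum_{n\ge2}\xi_n,\qquad \eta=\sum_{n\ge2}\eta_n
\]
with $\zeta|_{t=0}=Z$, $\zeta_2=bt+Z$, and $\xi_2=\frac12b^2Z$. The terms of index $n$ are homogeneous polynomials of degree $n$ in $t,\hbar,Z,Z',\dots$. Their coefficients are polynomials in $b^{\pm1},b',b'',\dots$.
\end{lemma}
\begin{proof}
The stated terms solve the first equation through degree $2$ and the second through degree $1$. Let $n\ge3$. Modulo terms already found, the second equation in degree $n-1$ reads $2b\eta_{n-1}=i\hbar\pa_t^2\zeta_n$. After eliminating $\eta_{n-1}$, the first equation in degree $n$ reads
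\[
 \Bigl(b^2+2b\zeta_2\pa_t-\frac{\hbar^2}{2b}\pa_t^3\Bigr)\zeta_n=2\xi_n+\text{known terms}.
\]
The operator maps $t^m$ to $b^2(1+2m)t^m$ plus lower powers of $t$, so it is invertible on polynomials. The unknown $\xi_n$ contributes $2\xi_n/b^2$ to $\zeta_n$, and is fixed by $\zeta_n|_{t=0}=0$.
\end{proof}

Set $\hbar=0$ in this solution, and define two real formal power series in $I$ by
\begin{equation}\label{EqBW}
 \sfb=\zeta_t\big|_{t=0,\,Z=-I}=\sum_jb_jI^j,\qquad
 \sfw=\sum_r(-\pa_s)^r\frac{\pa\xi}{\pa Z^{(r)}}\Big|_{Z=-I}=\sum_jw_jI^j .
\end{equation}
Thus $\sfw$ is the variational derivative of $\oint\xi\,ds$ with respect to $Z$. We have $b_0=b$ and $w_0=b^2/2$. Geometrically, $\sqrt I\,\sfb$ is the sine of the angle between the rays and the boundary.

We now match to the exterior. Let $\cR$ be the ring of those formal power series in $I,\sigma,\hbar$, with coefficients in $C^\infty(\T)$, whose monomials have nonnegative degree. The identity
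\begin{equation}\label{EqMonom}
 I^n\sigma^j\hbar^r=a^n\tau^j\eps^{2n+3r-j}
\end{equation}
embeds $\cR$ in $C^\infty(\T)[a][[\eps,\tau]]$, and sends distinct monomials to distinct monomials.

Take $Z=-I+\hbar\sigma X$ with $X\in\cR$ to be determined. On the boundary, the Airy factor equals $\Ai(-a+\tau X)=\tau\Ai'(-a)\sfS(X)$, where
\[
 \sfS''=\sigma^2(-I+\hbar\sigma X)\sfS,\qquad \sfS(0)=0,\quad \sfS'(0)=1 .
\]
Outside $\Omega$, put $x=t/h$ and $\Phi=\int_0^s\xi$, and seek $u=\tau\Ai'(-a)e^{i\Phi/\hbar}e^xF(s,x)$. The equation $\cL u=0$ becomes
\begin{equation}\label{EqExt}
 F_{xx}+2F_x=h\kappa g^{-1}(F+F_x)+\sigma^2\bigl[(g^{-1}(\xi-i\hbar\pa_s))^2-1\bigr]F .
\end{equation}
The coefficients on the right have nonnegative degree and are divisible by $\sigma$. The operator on the left is a bijection from polynomials vanishing at $x=0$ to all polynomials. So each $F|_{x=0}\in\cR$ determines a unique formal solution with coefficients polynomial in $x$. Let $\Gamma$ be the map $F|_{x=0}\mapsto(F+F_x)|_{x=0}$. Then $\Gamma=1+\cO(\sigma)$.

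The Cauchy data of the two solutions agree if $F|_{x=0}=\sfS(X)$ and
\begin{equation}\label{EqMatch}
 \Gamma\sfS(X)=i\sigma\eta\,\sfS(X)+\zeta_t\sfS'(X)\qquad\text{at }t=0 .
\end{equation}
This has the form $X=\mathcal T(X)$ with $\mathcal T\colon\cR\to\cR$, and every occurrence of $X$ in $\mathcal T$ carries a factor $\sigma$. It therefore has a unique solution, found order by order in $\sigma$. The total phase along the boundary has the form
\begin{equation}\label{EqTheta}
 \hbar^{-1}\oint\xi\,ds=L\eps^{-3}+\sum_{n\ge-1,\ j\ge0}\Theta_{n,j}(a)\,\eps^n\tau^j
\end{equation}
with polynomials $\Theta_{n,j}$.

\begin{lemma}[Coefficients of the phase]\label{LemCoef}
We have $\Theta_{-1,0}=-\frac a2\oint b^2ds$. Write $\arcsin x=\sum c_mx^{2m+1}$, so that $c_m>0$. For $m,j\ge0$, the coefficient of $a^{m+j}$ in $\Theta_{2j-1,2m+1}$ is the coefficient of $I^j$ in $c_m\oint\sfb^{2m+1}\sfw\,ds$.
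\end{lemma}
\begin{proof}
The first claim follows from $\xi_2=b^2Z/2$. For the second, compute modulo $\hbar$. Then $Z$ is constant, so \eqref{EqEik} gives $\eta=0$ and $\xi^2=1-I\sfb^2$ at $t=0$. By \eqref{EqExt}, $\Gamma$ is multiplication by $(1-\sigma^2I\sfb^2)^{1/2}$. Also $\sfS(X)=\sin(\sigma\sqrt IX)/(\sigma\sqrt I)$. Hence \eqref{EqMatch} gives
\[
 \sigma X\equiv I^{-1/2}\arcsin(\sigma\sqrt I\,\sfb)\pmod\hbar .
\]
Since $Z=-I+\hbar\sigma X$, the $\sigma$-dependent part of the coefficient of $\hbar^1$ in $\oint\xi\,ds$ is
\[
 \sum_mc_m\sigma^{2m+1}I^m\oint\sfb^{2m+1}\sfw\,ds .
\]
Now use \eqref{EqMonom}.
\end{proof}

\subsection{The model operator}

Put $Y=|\log\tau|^{2/3}$. Let
\[
 H(s)=-\pa_y^2+2\kappa(s)y+\tau^{-2}\one_{\{y<0\}}\quad\text{on }L^2(-Y,\infty),
\]
with the Dirichlet condition at $-Y$. Denote its eigenvalues by $E_\ell(s)$, $\ell\ge1$. Let $\phi_\ell(s,y)$ be the real normalized eigenfunctions with $\pa_y\phi_\ell(s,-Y)>0$.

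\begin{lemma}[Spectrum of the model operator]\label{LemGap}
For small $\tau$ we have $E_\ell\sim\ell^{2/3}$, uniformly in $\ell$, $s$, and $\tau$. For fixed $\ell$, $E_\ell\to b^2a_\ell$ as $\tau\to0$. For $\ell\le\tau^{-15}$, $E_{\ell+1}-E_\ell\gtrsim\tau^C$.
\end{lemma}
\begin{proof}
A Dirichlet condition at $y=0$ gives $E_\ell\le b^2a_\ell$. From below, compare with $-\pa_y^2+2\kappa|y|+\frac12\tau^{-2}\one_{\{y<0\}}$ on $\R$. Its eigenvalues are $\gtrsim\ell^{2/3}$ and increase to $b^2a_\ell$ as $\tau\to0$. This proves the first two claims.

Let $E=E_\ell$ and $\gamma=E_{\ell+1}-E_\ell$. A real unit vector $f$ in the span of $\phi_\ell$ and $\phi_{\ell+1}$ satisfies $\|(H-E)f\|\le\gamma$ and $\|f'\|\lesssim\tau^{-5}$. Pairing $(H-E)f$ with $2f'$ gives
\begin{equation}\label{EqVir1}
 f'(-Y)^2+\tau^{-2}f(0)^2=2\kappa+\cO(\gamma\tau^{-5}).
\end{equation}
Let $V$ be the potential of $H$. If $V\ge E$ on $(-Y,0)$, choose $f$ with $f(0)=0$. The Dirichlet problem on $(-Y,0)$ is then coercive, so $|f'(-Y)|\lesssim\gamma\tau^{-C}$.

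Otherwise choose $f$ with $f'(-Y)=0$, and put $\nu^2=Y+\max(E-\tau^{-2},0)$. Then $|V-E+\nu^2|\lesssim Y$ on $(-Y,0)$. Gronwall's inequality for $(f'^2+\nu^2f^2)^{1/2}$ gives $|f(0)|\lesssim\gamma e^{CY^{3/2}}=\gamma\tau^{-C}$. In both cases \eqref{EqVir1} forces $\gamma\gtrsim\tau^C$.
\end{proof}

\subsection{Floquet solutions}

\begin{definition}[Floquet solution]
A \emph{Floquet solution} of type $\ell$, phase $\Theta\in\R$, and accuracy $\varrho$ is a family of locally $H^2$ functions $u(s,y)$ on $\R\times(-Y,\infty)$, vanishing for $t\ge t_0/2$, such that $u(s+L,y)=e^{i\Theta}u(s,y)$ and
\[
 \cL u=\cO(\varrho),\qquad u=c\phi_\ell+\cO(\eps^{1/2}),\qquad \hbar\pa_su=ic\phi_\ell+\cO(\eps^{1/2}).
\]
Here $|c(s)|\sim1$, and the errors are measured in $L^2_y$, uniformly in $s$.
\end{definition}

We shall use the flux through the normal at $s$. Suppose that one of the functions $u,v$ vanishes near $t=t_0$ and that one vanishes near $y=-Y$. Then Green's formula gives
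\begin{equation}\label{EqFlux}
 W[u,v]:=\hbar\int(v\pa_su-u\pa_sv)g^{-1}dy,\qquad \pa_sW[u,v]=\eps^{-1}\int(u\cL v-v\cL u)g\,dy .
\end{equation}

\begin{prop}[Existence of Floquet solutions]\label{PropFloq}
\
\begin{enumerate}
\item For each $\ell\le\tau^{-15}$ there is a Floquet solution of type $\ell$, phase $L\eps^{-3}-\frac1{2\eps}\oint E_\ell\,ds$, and accuracy $\eps^2\tau^{-C}$. All bounds are uniform in $\ell$.
\item For each fixed $\ell$ there is one of type $\ell$, accuracy $\cO(\eps^\infty)$, and phase $\Theta_\ell=L\eps^{-3}+\eps^{-1}S_\ell(\eps,\tau)$. Here $S_\ell$ is real and smooth on $[0,1)^2$, and $\Theta_\ell$ has the expansion \eqref{EqTheta} with $a=a_\ell$.
\end{enumerate}
\end{prop}
\begin{proof}
If $\Phi'=1-\frac12\eps^2E(s)$, then
\begin{equation}\label{EqConj}
 e^{-i\Phi/\hbar}\cL e^{i\Phi/\hbar}=H(s)-E-2i\eps\pa_s+\eps^2\cL_2 .
\end{equation}
Here $\cL_2$ is a combination of $1,\pa_y,\pa_s,\pa_s^2$ with coefficients bounded polynomially in $y$, $E$, and $E'$.

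\pfstep{Part (1).} Take $E=E_\ell$. Since $\pa_s\phi_\ell\perp\phi_\ell$, we may set
\[
 u=e^{i\Phi/\hbar}\bigl(\phi_\ell+2i\eps(H-E_\ell)^{-1}\pa_s\phi_\ell\bigr),
\]
cut off at $t\sim t_0$. The terms of order $1$ and $\eps$ in \eqref{EqConj} cancel. By Lemma~\ref{LemGap}, the reduced resolvent has norm $\lesssim\tau^{-C}$. The potential of $H-E_\ell$ is $\gtrsim y$ for $y\gg\tau^{-10}$, so the energy estimate gives a bound of the same form from $L^2$ to $H^1$ with any fixed polynomial weight. Differentiating the eigenvalue equation in $s$ now bounds the finitely many weighted derivatives that occur in the error by $\tau^{-C}$.

\pfstep{Part (2).} Write the formal solution as $e^{i\Phi/\hbar}U$ and expand $U$ in $(\eps,\tau)$. For $y\ge0$, its coefficients are combinations of $\Ai(by-a)$ and $\Ai'(by-a)$ with coefficients polynomial in $y$. For $x\le0$, they are polynomials times $e^x$. All are Schwartz functions on the respective half lines. Sum $U$ and $\eps^{-2}(\xi-1)$ by Borel's lemma. Correct the $\cO(\eps^\infty)$ mismatch of Cauchy data, and cut off at $t\sim t_0$ and $y\sim-1$. This gives $\cL u=\cO(\eps^\infty)$.

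At $\eps=0$, equations \eqref{EqExt} and \eqref{EqMatch} are real. Hence $\Im\xi=\cO(\hbar)$ and $|e^{i\Phi/\hbar}|\sim1$ over one period. Moreover $U=\Ai(by-a)\one_{\{y>0\}}+o(1)$. By \eqref{EqConj}, $(H-E)U=\cO(\eps)$ with $E=b^2a_\ell+o(1)$. Lemma~\ref{LemGap} shows that $U$ is within $\cO(\eps)$ of a multiple of $\phi_\ell$.

Finally, $|W[u,\bar u]|\sim1$, and this flux is constant modulo $\cO(\eps^\infty)$ by \eqref{EqFlux}. Over one period it is multiplied by the squared modulus of $\exp(i\hbar^{-1}\oint\xi\,ds)$. So $\Im\oint\xi\,ds=\cO(\eps^\infty)$. As $\delta$ is irrational, its Taylor coefficients vanish, and we remove it by subtracting a constant from $\xi$.
\end{proof}

\section{From quasimodes to resonances and back}\label{SRes}

At $w=\log k-i\pi/2$, the kernel of $A=A(w)$ is the kernel $\frac i4H_0(k|x-x'|)$ of the outgoing resolvent $R_0(k)$. The operator $\Im A$ has kernel $\frac14J_0(k|x-x'|)$. It is nonnegative and has trace $|\Omega|/4$. We call a sequence of parameters $(\eps,\tau)\to0$ \emph{resonant} if
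\[
 D(\alpha,\log k-i\pi/2)=0\quad\text{for some }\alpha=h^{-2}+\cO(\eps^\infty).
\]
Isospectral wells have the same resonant sequences.

\subsection{Quasimodes produce resonances}

\begin{lemma}[Existence of resonances]\label{LemQR}
Fix $\ell$. Every sequence with $\Theta_\ell(\eps,\tau)\in2\pi\Z$ is resonant.
\end{lemma}
\begin{proof}
The Floquet solution is periodic, so it defines a compactly supported $u\in H^2(\R^2)$ with $\|u\|_{L^2(\Omega)}\sim\eps$. Applying $R_0(k)$ to its equation gives $(1-h^{-2}A)u=\cO(\eps^\infty)$ on $\Omega$. It thus suffices to show that for real $x$ at distance $d>0$ from the spectrum of $A$,
\begin{equation}\label{EqDiss}
 \|(x-A)^{-1}\|\le d^{-1}+2d^{-2}\tr\Im A .
\end{equation}
By approximation with finite rank compressions, we may assume that $A$ is a matrix, with eigenvalues $z_j$. For $R=(x-A)^{-1}$ we have $\Im R=R(\Im A)R^*\ge0$ and
\[
 \tr\Im R=\sum_j\frac{\Im z_j}{|x-z_j|^2}\le d^{-2}\tr\Im A .
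\]
Put $R$ in triangular form in an orthonormal basis. Its diagonal has norm at most $d^{-1}$. The entries above the diagonal are those of $2i\Im R$, so they form a matrix of norm at most $2\|\Im R\|_{\rm HS}\le2\tr\Im R$. This proves \eqref{EqDiss}.
\end{proof}

\subsection{Resonances satisfy a quantization condition}

\begin{prop}[Quantization]\label{PropQuant}
Let $\Omega\in\cC$. Along a resonant sequence there are indices $\ell\le\tau^{-15}$ such that every Floquet solution of type $\ell$, phase $\Theta$, and accuracy $\varrho$ satisfies
\[
 \dist(\Theta,2\pi\Z)\lesssim\eps^{-1}\tau^{-10}\varrho+\cO(\eps^\infty).
\]
\end{prop}
\begin{proof}
Let $f=\alpha Af$ with $\|f\|=1$. Extend $f$ from $\Omega$ to the plane by $v=\alpha R_0(k)\one_\Omega f$.

\pfstep{Step 1. Exterior decay.} Put $R=\max\kappa^{-1}$. By Blaschke's rolling theorem, $\Omega$ is contained in a disk of radius $R$ tangent to $\pa\Omega$ at any prescribed point. In polar coordinates about its center, Graf's addition formula gives, for $r>R$,
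\[
 v=\frac{i\alpha}4\sum_nf_nH_n(kr)e^{in\vartheta},\qquad
 \sum_n|f_n|^2=4\langle(\Im A)f,f\rangle=4\Im\alpha^{-1}=\cO(\eps^\infty).
\]
Since $|v|\lesssim|\alpha|$, we also have $\sum|f_nH_n(kR)|^2\lesssim1$. We claim that for every $N$ there is $N'$ such that
\begin{equation}\label{EqHankel}
 |H_n(kr)|\le\eps^N|H_n(kR)|+\eps^{-N'}\qquad\text{for }n\in\Z,\ r\ge r_0:=R+\eps^2Y/4 .
\end{equation}

We use the following facts \cite[\S\S8.2, 13.73, 13.74]{Wa}. The modulus $|H_n(x)|$ increases with $|n|$ and decreases with $x$. For $n\ge1$, $|G_n|$ is decreasing, where $G_n(x)=\sqrt xH_n(x)$. The numbers $H_n(n)$ and $H_n'(n)$ are bounded. Finally, $G_n''=qG_n$ with $q=(n^2-\frac14)x^{-2}-1$.

Let $M$ be large and $n_0=\lceil kR+MY/\eps\rceil$. For $|n|\ge n_0$, we have $q\gtrsim MY\eps^2$ on $[kR,kr_0]$, an interval of length $\sim Y/\eps$. Since $|G_n|''\ge q|G_n|$ and $|G_n|'\le0$,
\[
 |G_n(kR)|\ge\cosh(c\sqrt MY^{3/2})\,|G_n(kr_0)|\ge\tfrac12\tau^{-c\sqrt M}|G_n(kr_0)|.
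\]
For large $M$ this gives \eqref{EqHankel}. For $|n|\le n_0$, use $|H_n(kr)|\le|H_{n_0}(kR)|$. The coefficient $q$ belonging to $n_0$ is $\cO(MY\eps^2)$ on $[kR,n_0]$. Gronwall's inequality bounds $|H_{n_0}(kR)|$ by a fixed power of $\eps^{-1}$ times $e^{C(MY)^{3/2}}$, and hence by some $\eps^{-N'}$. This proves \eqref{EqHankel}.

Thus $v=\cO(\eps^\infty)$ in $L^2$ on the circles of bounded radius $r\ge r_0$. Vary the disk and apply interior elliptic estimates. We find that $v$ and $\nabla v$ are $\cO(\eps^\infty)$ for $-Y\le y\le-Y/2$. Cut $v$ off in this region and normalize. From now on, $v\in H^2(\R^2)$ vanishes for $y\le-\frac34Y$, and
\[
 \|v\|=1,\qquad\|\cL v\|=\cO(\eps^\infty),\qquad\|\nabla v\|\lesssim\hbar^{-1}.
\]

\pfstep{Step 2. Concentration at the boundary.} Pairing the equation with $x\cdot\nabla v$ gives
\[
 \frac1{2h^2}\int_{\pa\Omega}(x\cdot n)|v|^2=k^2+h^{-2}\int_\Omega|v|^2+\cO(\eps^\infty).
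\]
Hence $\int_{\pa\Omega}|v|^2\gtrsim\tau^2\eps^{-2}$.

Next, let $\lambda=\hbar^{-2}$ for $t>0$ and $\lambda=k^2$ for $t<0$. Put
\[
 F_\pm(t)=\oint\bigl(|v_t|^2\pm(\lambda|v|^2-g^{-2}|v_s|^2)\bigr)g\,ds .
\]
We omit errors that are $\cO(\eps^\infty)$ in $L^1_t$. On either side of $t=0$, the equation cancels all terms of $F_+'$ except those in which $g$ is differentiated. So $F_+$ and $F_+'$ are $\cO(\hbar^{-2})$ in $L^1(0,t_0)$ and in $L^1(-t_0,0)$, and $F_+=\cO(\hbar^{-2})$ pointwise. The equation also gives $F_-=\pa_t\Re\oint v_t\bar vg\,ds$.

Integrate $F_++F_-$ against $\chi(y)^2$, where $\chi$ is a cutoff equal to $1$ on $[0,1]$. The result is $\|\chi v_t\|^2\lesssim\eps^{-4}+\eps^{-2}\|\chi v_t\|$. Now replace $v$ by $\eps v$. In the norm of $L^2(ds\,dy)$ on $\{t<t_0\}$, we have shown that
\begin{equation}\label{EqConc}
 \|v\|+\|\hbar\pa_sv\|+\|\chi\pa_yv\|\lesssim1,\qquad \oint|v(s,0)|^2ds\gtrsim\tau^2 .
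\end{equation}

\pfstep{Step 3. Overlap with a transverse mode.} Let $\psi(y)=r^{-1}\psi_0(y/r)$, where $\psi_0\in C_c^\infty(0,1)$ has integral $1$, and $r$ is a small constant times $\tau^2$. Let $\langle\cdot,\cdot\rangle$ denote the inner product in $y$. By \eqref{EqConc}, $\langle v,\psi\rangle$ differs from $v(\cdot,0)$ by $\cO(\sqrt r)$ in $L^2_s$. Its norm is therefore $\gtrsim\tau$.

We have $\|\psi\|\sim\tau^{-1}$ and $\langle H\psi,\psi\rangle\lesssim\tau^{-6}$. For $\ell>\tau^{-15}$ we have $E_\ell\gtrsim\tau^{-10}$, so the component of $\psi$ along these modes has norm $\lesssim\tau^2$. By the Cauchy--Schwarz inequality, some $\ell\le\tau^{-15}$ satisfies
\[
 \|\langle v,\phi_\ell\rangle\|_{L^2_s}\gtrsim\tau^{2+15/2}\ge\tau^{10}.
\]

\pfstep{Step 4. Flux.} Let $u$ be a Floquet solution of type $\ell$. Put $W_+=W[u,v]$ and $W_-=W[\bar u,v]$. By \eqref{EqConc} and the definition of a Floquet solution,
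\[
 c^{-1}W_+-\bar c^{-1}W_-=2i\langle v,\phi_\ell\rangle+\cO(\eps^{1/2})\quad\text{in }L^2(0,L).
\]
So $|W_\pm(s)|\gtrsim\tau^{10}$ for some $s$ and some sign. On the other hand, $W_\pm(s+L)=e^{\pm i\Theta}W_\pm(s)$. By \eqref{EqFlux}, the variation of $W_\pm$ over a period is $\lesssim\eps^{-1}\varrho+\cO(\eps^\infty)$. The proposition follows.
\end{proof}

\subsection{The invariants}

For $f\in C^\infty(0,\infty)$, define $f(\sfb)$ by Taylor expansion about $b$.

\begin{prop}[Whispering gallery invariants]\label{PropInv}
Let $\Omega,\tilde\Omega\in\cC$ be isospectral. Then for every $f\in C^\infty(0,\infty)$,
\begin{equation}\label{EqInv}
 \oint f(\sfb)\sfw\,ds=\oint f(\tilde\sfb)\tilde\sfw\,ds\qquad\text{in }\R[[I]].
\end{equation}
\end{prop}
\begin{proof}
By Theorem~\ref{ThmReg}, $L=\tilde L$.

\pfstep{Step 1. Matching the modes.} Fix $\ell$. For a large integer $m$ put $\tau=(2\pi m/L)^{-\delta/3}$. Choose $\eps_j$ such that
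\[
 \Theta_\ell(\eps_j,\tau)=2\pi\bigl(m+j\lfloor m^{3/5}\rfloor\bigr),\qquad 0\le j\le\tau^{-15}.
\]
By Lemma~\ref{LemQR}, these parameters are resonant for $\Omega$ as $m\to\infty$, and hence for $\tilde\Omega$. Proposition~\ref{PropQuant}, applied to $\tilde\Omega$, attaches an index $\tilde\ell\le\tau^{-15}$ to each of them. By the pigeonhole principle, two of them, $\eps$ and $\eps'$, receive the same index. They satisfy
\begin{equation}\label{EqSep}
 \eps^{1/5}\lesssim|1/\eps-1/\eps'|\lesssim\tau^{-15}\eps^{1/5}.
\end{equation}

Use the Floquet solution of type $\tilde\ell$ from Proposition~\ref{PropFloq}(1). Its phase minus $\Theta_\ell$ is within $\cO(\eps^{1/2})$ of $2\pi\Z$ at both $\eps$ and $\eps'$. This difference has the form
\[
 \Lambda\eps^{-1}+\Lambda_0+\cO(\eps),\qquad \Lambda=-\frac12\oint\tilde E_{\tilde\ell}\,ds-S_\ell(0,\tau)=\cO(\tau^{-10}),
\]
with $\Lambda_0$ independent of $\eps$. By \eqref{EqSep}, $\Lambda(1/\eps-1/\eps')$ tends to $0$, so it is $\cO(\eps^{1/2})$. Thus $\Lambda\to0$, and $\tilde\ell$ is bounded by Lemma~\ref{LemGap}. Pass to a subsequence on which $\tilde\ell$ is constant.

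\pfstep{Step 2. Matching the expansions.} Now use Proposition~\ref{PropFloq}(2). The function $G=\tilde\Theta_{\tilde\ell}-\Theta_\ell$ is within $\cO(\eps^\infty)$ of $2\pi\Z$ at $\eps$ and $\eps'$. By \eqref{EqSep}, its two values differ by $o(1)$, and hence by $\cO(\eps^\infty)$. So $\pa_\eps G=\cO(\eps^\infty)$ at an intermediate point. Since $\delta$ is irrational, distinct monomials $\eps^n\tau^j$ have distinct orders of magnitude. Therefore
\[
 \tilde\Theta_{n,j}(a_{\tilde\ell})=\Theta_{n,j}(a_\ell)\qquad\text{for all }n\ne0\text{ and all }j .
\]
The case $(n,j)=(-1,0)$ gives $a_{\tilde\ell}=ra_\ell$, where $r=\oint b^2/\oint\tilde b^2$ does not depend on $\ell$. As $\ell$ is arbitrary, $\tilde\Theta_{n,j}(ra)=\Theta_{n,j}(a)$ as polynomials in $a$, for $n\ne0$.

\pfstep{Step 3. Conclusion.} Lemma~\ref{LemCoef} with $j=0$ gives $\oint b^{2m+3}=r^m\oint\tilde b^{2m+3}$ for all $m\ge0$. By polynomial approximation,
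\[
 \oint f(b)b^3\,ds=\oint f(\sqrt r\,\tilde b)\tilde b^3\,ds
\]
for every continuous $f$ on $(0,\infty)$. Taking $f(x)=x^{-3}$ gives $L=r^{-3/2}\tilde L$, so $r=1$. Lemma~\ref{LemCoef} now gives \eqref{EqInv} for odd polynomials $f$. These are dense in $C^\infty$ of any compact subinterval of $(0,\infty)$.
\end{proof}

\section{Recovering the curvature}\label{SRec}

\subsection{The highest derivatives in the invariants}

\begin{lemma}[Structure of $b_j$ and $w_j$]\label{LemStruct}
Each monomial of $b_j$ and of $w_j$ in \eqref{EqBW} contains an even number of $s$-derivatives, and at most $2j$. For $j\ge1$, the only term of $b_j$ containing $b^{(2j)}$ is $C_jb^{-4j}b^{(2j)}$, where $C_j\ne0$ is a universal constant.
\end{lemma}
\begin{proof}
Set $\hbar=0$ in Lemma~\ref{LemInt}, so that only even degrees $n$ occur. Count the derivatives falling on $b$ and $Z$ together. By induction, the monomials of $\zeta_n$ and $\xi_n$ contain an even number of derivatives, at most $n-2$. Those of $\eta_n$ contain an odd number, at most $n-1$. Since $b_j$ and $w_j$ come from $\zeta_{2j+2}$ and $\xi_{2j+2}$, the first claim follows.

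The same count shows that the monomials attaining these bounds satisfy, with $\vartheta=\theta-s$, the reduced system
\[
 2\vartheta_s+b^3t+\vartheta_t^2=\zeta\zeta_t^2,\qquad \zeta_s+\vartheta_t\zeta_t=0 .
\]
The coefficient of $b^{(2j)}$ in $b_j$ depends on $b$ alone. We can therefore find it by linearizing at constant $b$, where $\zeta=z:=bt-I$ and $\vartheta_t=0$. For the variation $\dot b=e^{\nu s}$, write $\dot\zeta=e^{\nu s}G(z)$. The linearized equations are
\[
 2\dot\vartheta_s+3b^2t\dot b=b^2\dot\zeta+2bz\dot\zeta_t,\qquad \dot\zeta_s+b\dot\vartheta_t=0 .
\]
Eliminating $\dot\vartheta$ gives $2zG''+3G'+2\nu^2b^{-4}G=3/b$, with $G(-I)=0$. The unique power series solution is
\[
 G(z)=\frac{3b^3}{2\nu^2}\Bigl(1-\frac{G_0(z)}{G_0(-I)}\Bigr),\qquad G_0(z)=\frac{\sin(2\nu b^{-2}\sqrt z)}{\sqrt z}.
\]
With $x=2\nu b^{-2}\sqrt I$, we conclude that
\[
 1+\sum_{j\ge1}C_j\Bigl(\frac x2\Bigr)^{2j}=bG'(-I)=\frac{3(x\coth x-1)}{x^2}.
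\]
Thus $C_j$ is a nonzero multiple of the Bernoulli number $B_{2j+2}$, which is nonzero.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmCurv}}

Let $\tilde\Omega$ be isospectral to $\Omega$. By Theorem~\ref{ThmReg} we have $\tilde\Omega\in\cC$, so \eqref{EqInv} holds. Conditions (K1)--(K3) hold for $b$ as well as for $\kappa$.

\pfstep{Step 1. Differential equations.} The common regular values of $b$ and $\tilde b$ form an open dense subset of $(0,\infty)$. Over a small interval $U$ of such values, $b$ has finitely many inverse functions $s_i(c)$. Put $p_i(c)=|b'(s_i(c))|$, and define $\tilde p_i$ in the same way.

In the variable $c=b(s)$ we have $\pa_s=\pm p\,\pa_c$. The sign drops out of $b_j$ and $w_j$ by Lemma~\ref{LemStruct}. Take $f\in C_c^\infty(U)$ in \eqref{EqInv} and integrate by parts. The coefficient of $I^j$ gives
\begin{equation}\label{EqT}
 \sum_i\mathcal T_j[p_i]=\sum_i\mathcal T_j[\tilde p_i]\quad\text{on }U,
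\end{equation}
where
\[
 \mathcal T_j[p]=\sum_{r=0}^j\frac{(-\pa_c)^r}{r!}\sum_{\substack{j_0+\dots+j_r=j\\ j_1,\dots,j_r\ge1}}\frac{w_{j_0}b_{j_1}\cdots b_{j_r}}p .
\]
In particular $\mathcal T_0[p]=c^2/2p$.

Up to sign, $b^{(m)}$ equals $p^{m-1}p^{(m-1)}$ plus terms with lower derivatives of $p$. For $j\ge1$, Lemma~\ref{LemStruct} therefore shows that $\mathcal T_j$ has order $2j$, and that this order is reached only by the term with $r=1$ and $j_0=0$. Thus
\begin{equation}\label{EqTop}
 \mathcal T_j[p]=-\tfrac12C_jc^{2-4j}p^{2j-2}p^{(2j)}+R_j(c,p,\dots,p^{(2j-1)}),
\end{equation}
where $R_j$ is real analytic for $c,p>0$.

\pfstep{Step 2. The functions $p_i$ are determined.} The interval $U$ contains an open subinterval on which any two of the functions $p_i,\tilde p_i$ are either identical or nowhere equal. Call such an interval \emph{good}. The union of the good intervals is dense.

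On a good interval, let $q_1,\dots,q_N$ be the distinct functions that occur with different multiplicities in the lists $(p_i)$ and $(\tilde p_i)$. Let $n_1,\dots,n_N\ne0$ be the differences of the multiplicities. Suppose $N\ge1$. For $j=1,\dots,N$, differentiate \eqref{EqT} exactly $2N-2j$ times. By \eqref{EqTop},
\[
 \sum_{i=1}^Nn_iq_i^{2j-2}q_i^{(2N)}=\text{an analytic function of $c$ and the $q_i^{(m)}$ with $m<2N$}.
\]
The numbers $q_i^2$ are distinct, so the Vandermonde matrix on the left is invertible. Hence $(q_1,\dots,q_N)$ solves an analytic system of ordinary differential equations, and each $q_i$ is analytic.

If some $p_i$ were analytic, then $b$ would be analytic on an interval, since $b'=\pm p_i(b)$. This is excluded by (K2). So none of the $q_i$ occurs in the list $(p_i)$, and all $n_i$ have the same sign. But \eqref{EqT} with $j=0$ says that $\sum n_i/q_i=0$, a contradiction. The two lists therefore agree on every good interval.

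\pfstep{Step 3. Assembling the curve.} By \eqref{EqInv} at order $I^0$, the functions $b$ and $\tilde b$ have the same distribution. It has no atoms by (K1), so $\tilde b$ is not constant on any interval. Thus $\tilde b(s)$ lies in a good interval for a dense set of $s$. By Step~2, the infinite jet of $\tilde b$ at such a point belongs to the image of the map
\[
 \T\times\{+,-\}\ni(s,\pm)\mapsto\bigl((\pm1)^mb^{(m)}(s)\bigr)_{m\ge0}.
\]
This image is compact in the product topology, so it contains every jet of $\tilde b$. By (K3), the map is a homeomorphism onto its image. After reflecting $\tilde\Omega$ if necessary, we obtain a continuous $\psi\colon\T\to\T$ with $\tilde b^{(m)}=b^{(m)}\circ\psi$ for all $m$.

In particular, $\tilde b$ is a Morse function. Away from its finitely many critical points, $\psi$ is smooth, and comparing the cases $m=0$ and $m=1$ gives $\psi'=1$. Hence $\tilde\kappa(s)=\kappa(s+s_0)$, and the wells are congruent.\qed

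\subsection{Proof of Theorem~\ref{ThmMain}}

By Theorems~\ref{ThmIrr} and~\ref{ThmCurv}, it suffices to check that (K1)--(K3) hold on a residual subset of $\cC$. Support functions $\mathsf h(\varphi)$ identify $\cC$ with the open subset of $C^\infty(\mathbb S^1)$ on which the radius of curvature $\rho=\mathsf h+\mathsf h''$ is positive. Since $ds=\rho\,d\varphi$ and $\kappa=1/\rho$, each condition is equivalent to the same condition for $\rho(\varphi)$.

Nowhere analytic functions are residual in $C^\infty$ \cite{Mo}, and $\rho$ is analytic exactly where $\mathsf h$ is. This gives (K2). If (K1) or (K3) fails, then either $\rho'=\rho''=0$ at a point, or $\rho'=\rho'''=0$ at a point, or
\[
 (\rho,\rho',\rho'')(\varphi_1)=(\rho,\pm\rho',\rho'')(\varphi_2)\quad\text{for some }\varphi_1\ne\varphi_2 .
\]
These are two independent conditions on the jet of $\mathsf h$ at one point, or three on its jets at two points. By the multijet transversality theorem \cite[Theorem II.4.13]{GG}, they are avoided on a residual set.\qed

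\begin{thebibliography}{GWW}

\bibitem[BB]{BB} V. M. Babich and V. S. Buldyrev, \emph{Short-Wavelength Diffraction Theory: Asymptotic Methods}, Springer, 1991.

\bibitem[BDM]{BDM} S. Balac, M. Dauge, and Z. Moitier, Asymptotics for 2D whispering gallery modes in optical micro-disks with radially varying index, arXiv:2003.14315.

\bibitem[BW]{BW} C. M. Bender and T. T. Wu, Anharmonic oscillator, \emph{Phys. Rev.} 184 (1969), 1231--1260.

\bibitem[CH]{CH} T. J. Christiansen and P. D. Hislop, Maximal order of growth for the resonance counting functions for generic potentials in even dimensions, \emph{Indiana Univ. Math. J.} 59 (2010), 621--660.

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, A semi-classical inverse problem II: reconstruction of the potential, in \emph{Geometric Aspects of Analysis and Mechanics}, Birkh\"auser, 2011.

\bibitem[DKW]{DKW} J. De Simoi, V. Kaloshin, and Q. Wei, Dynamical spectral rigidity among $\Z_2$-symmetric strictly convex domains close to a circle, \emph{Ann. of Math.} 186 (2017), 277--314.

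\bibitem[EG]{EG} A. Eremenko and A. Gabrielov, Irreducibility of some spectral determinants, arXiv:0904.1714.

\bibitem[GG]{GG} M. Golubitsky and V. Guillemin, \emph{Stable Mappings and Their Singularities}, Springer, 1973.

\bibitem[GWW]{GWW} C. Gordon, D. Webb, and S. Wolpert, Isospectral plane domains and surfaces via Riemannian orbifolds, \emph{Invent. Math.} 110 (1992), 1--22.

\bibitem[Ha]{Ha} R. L. Hall, Geometric spectral inversion, \emph{J. Phys. A} 28 (1995), 1771--1786.

\bibitem[HZ]{HZ} H. Hezari and S. Zelditch, One can hear the shape of ellipses of small eccentricity, \emph{Ann. of Math.} 196 (2022), 1083--1134.

\bibitem[HM]{HM} P. Hintz and A. Moser, The asymptotic behavior of simple eigenvalues of particle-in-well systems, arXiv:2508.13545.

\bibitem[HST]{HST} T. Hu, J. Shi, and Q. Tang, Strictly convex Steklov-isospectral plane domains, arXiv:2608.10557.

\bibitem[Ka]{Ka} M. Kac, Can one hear the shape of a drum?, \emph{Amer. Math. Monthly} 73 (1966), 1--23.

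\bibitem[MM]{MM} S. Marvizi and R. Melrose, Spectral invariants of convex planar regions, \emph{J. Differential Geom.} 17 (1982), 475--502.

\bibitem[Mo]{Mo} D. Morgenstern, Unendlich oft differenzierbare nicht-analytische Funktionen, \emph{Math. Nachr.} 12 (1954), 74.

\bibitem[PT]{PT} G. Popov and P. Topalov, Invariants of isospectral deformations and spectral rigidity, arXiv:0906.0449.

\bibitem[PV]{PV} G. Popov and G. Vodev, Resonances near the real axis for transparent obstacles, \emph{Comm. Math. Phys.} 207 (1999), 411--438.

\bibitem[Sa]{Sa} L. A. Santal\'o, \emph{Integral Geometry and Geometric Probability}, Addison-Wesley, 1976.

\bibitem[Si]{Si} B. Simon, The bound state of weakly coupled Schr\"odinger operators in one and two dimensions, \emph{Ann. Physics} 97 (1976), 279--288.

\bibitem[TZ]{TZ} S.-H. Tang and M. Zworski, From quasimodes to resonances, \emph{Math. Res. Lett.} 5 (1998), 261--272.

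\bibitem[Wa]{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem[Ze]{Ze} S. Zelditch, Inverse spectral problem for analytic domains, II: $\Z_2$-symmetric domains, \emph{Ann. of Math.} 170 (2009), 205--269.

\end{thebibliography}

\end{document}
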